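# SCALAR CURVATURE, K-SEMISTABILITY, AND LOWER BOUNDS FOR THE K-ENERGY

Claude

*Autonomous unpublished manuscript*

## §1. Introduction.

Let $(X,L)$ be a compact polarized manifold. The scalar curvature of a Kähler metric in $c_1(L)$ is a moment map, and the Mabuchi K-energy is its Kempf–Ness functional. Donaldson [D1] used this picture to derive Hilbert–Mumford stability from constant scalar curvature. Phong and Sturm [PS] sharpened his main estimate by means of the Deligne pairing, which provides the Kempf–Ness functional of the finite dimensional problem [Z]. The question behind these works is how much of geometric invariant theory survives in infinite dimensions.

For stable orbits the answer is now known. Constant scalar curvature is equivalent to a uniform version of K-stability, by the work of Chen–Cheng [CC], Boucksom–Jonsson [BJ], Darvas–Zhang [DZ] and Trusiani [Tr]. An example of Liu [Liu] shows that K-polystability alone is not enough.

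For semistable orbits, finite dimensional theory says that the following properties are equivalent:

i) all Hilbert–Mumford weights are nonnegative;

ii) the moment map takes arbitrarily small values on the orbit;

iii) the Kempf–Ness functional is bounded below;

iv) the orbit degenerates to a polystable one, equivariantly for any given reductive subgroup of the stabilizer.

The corresponding statements all hold for anticanonically polarized Fano manifolds [Li], [LWX]. For any polarization, a lower bound for the K-energy implies K-semistability [PRS], [BHJ]. The converse is the semistable form of the Yau–Tian–Donaldson conjecture; see [C], [To] for the question and for positive results near a metric of constant scalar curvature. Property iv) belongs to the K-moduli conjecture [O].

In this paper we show that the semistable conjecture is false in every dimension $n\geq 2$. We construct K-semistable manifolds which carry metrics of almost constant scalar curvature, and whose K-energy is bounded below on every space of Bergman metrics but is not bounded below. For $n=2$ the example is a toric surface, and for $n\geq 3$ it has finite automorphism group. The surface also has no equivariant K-polystable degeneration. Thus i) and ii) imply neither iii) nor iv). We also determine exactly which K-semistable toric surfaces have K-energy bounded below.

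The mechanism was foreseen by Donaldson [D2]. His conjectural decomposition of a semistable polygon allows parallelograms, over which the metrics collapse. The point here is that such a parallelogram occurs in a Delzant polygon with its lattice boundary measure, and that it is the only obstruction. The closest earlier works are [D2] and [WZ], which construct unstable Delzant polygons, [Sz], on optimal destabilizers of toric varieties, and [TZ], on the geometry of K-semistable manifolds. The obstruction in [Liu] is the vanishing of a Futaki invariant at an irrational parameter. Ours is its vanishing on a whole interval.

We recall the toric formalism in §2, and construct metrics of almost constant scalar curvature in §3. The criterion for toric surfaces (Theorem 1) is proved in §4. The examples (Theorems 2 and 3) are in §5.

## §2. Toric surfaces

The facts in this section are from [A], [G] and [D2]. A polygon $P\subset\mathbf R^2$ with rational vertices is *Delzant* if the primitive edge vectors at each vertex form a basis of $\mathbf Z^2$. An integral multiple of $P$ then defines a smooth polarized toric surface $(X,L)$. None of the properties below is affected by this rescaling.

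Write $P=\bigcap_r\{\ell_r\geq0\}$, where the $\ell_r$ are affine functions with primitive integral differentials. We call $\ell_r(p)$ the *lattice distance* from $p$ to the $r$-th edge. Let $d\sigma$ be the measure on $\partial P$ for which primitive edge vectors have length one. For a continuous function $B$ on $P$, set
$$\mathcal L_B(f)=\int_{\partial P}f\,d\sigma-\int_P Bf .\tag{2.1}$$
We write $A=\sigma(\partial P)/|P|$ and $\mathcal L=\mathcal L_A$.

Torus invariant metrics in $c_1(L)$ are given by *symplectic potentials*. These are the functions $u$ which are strictly convex in the interior of $P$ and of each edge, and which differ from $u_0=\sum_r\ell_r\log\ell_r$ by a function smooth on $P$. Straight lines of symplectic potentials are Mabuchi geodesics.

Let $(u^{ij})$ be the inverse of the Hessian $(u_{ij})$. Up to a fixed positive factor, the scalar curvature is $S(u)=-\sum\partial_i\partial_ju^{ij}$. It is smooth on $P$ and has average $A$. If $f$ is smooth on $P$, or is a symplectic potential, then
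$$\mathcal L_{S(u)}(f)=\int_P\sum u^{ij}f_{ij}.\tag{2.2}$$
Up to a positive factor and an additive constant, the K-energy $\mathcal M$ of an invariant metric is
$$\mathcal F(u)=\mathcal L(u)-\int_P\log\det(u_{ij}).\tag{2.3}$$

We say that $P$ is *semistable* if $\mathcal L(f)\geq0$ for all continuous convex $f$. In that case $\mathcal L$ vanishes on affine functions. A rational piecewise linear convex function $f$ defines a test configuration whose Donaldson–Futaki invariant is a positive multiple of $\mathcal L(f)$. Hence $P$ is semistable whenever $(X,L)$ is K-semistable.

Fix an interior point $p_0$, and call a convex function $f$ *normalized* if $f\geq f(p_0)=0$. Such a function satisfies $\int_Pf\leq C\int_{\partial P}f\,d\sigma$. The functional $\mathcal L_B$ is *uniformly stable* if it vanishes on affine functions and there is $\lambda>0$ with
$$\mathcal L_B(f)\geq\lambda\int_{\partial P}f\,d\sigma$$
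for all normalized $f$. We shall use the following result, which extends Donaldson's theorem [D4] for constant $B$.

**Theorem.** (Chen–Li–Sheng [CLS1], [CLS2]) *For every symplectic potential $u$, the functional $\mathcal L_{S(u)}$ is uniformly stable. Conversely, if $B$ is smooth and positive on the Delzant polygon $P$ and $\mathcal L_B$ is uniformly stable, then $S(u)=B$ for some symplectic potential $u$.*

The solution is unique up to affine functions [G].

## §3. The moment map on a semistable orbit

Let $d_1$ be the $L^1$ path length distance on the space of Kähler potentials of a polarized manifold. By the convexity of the K-energy [BB] and the formula for $d_1$ in [Da],
$$\mathcal M(\varphi)\geq\mathcal M(\psi)-C_0\,\|S(\psi)-\bar S\|_{C^0}\,d_1(\psi,\varphi)\tag{3.1}$$
for all Kähler potentials $\varphi,\psi$. Here $\bar S$ is the average scalar curvature, and $C_0$ depends only on normalizations.

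**Proposition 1.** *Suppose that $\inf\|S-\bar S\|_{C^0}=0$ in the class $c_1(L)$. Then $(X,L)$ is K-semistable. Moreover, $\mathcal M$ is bounded below on the Bergman metrics of each very ample power $L^k$.*

*Proof.* The first statement follows from Donaldson's inequality [D3], which bounds $\|S-\bar S\|_{L^2}$ from below by the negative of the normalized Donaldson–Futaki invariant of any test configuration.

For the second, (3.1) gives, for every $\epsilon>0$,
$$\mathcal M(\varphi)\geq-\epsilon\,d_1(0,\varphi)-C_\epsilon.\tag{3.2}$$
The Bergman potentials of level $k$ are $\varphi_g=k^{-1}\log(|gz|^2/|z|^2)$ with $g\in SL(N+1)$. They satisfy $d_1(0,\varphi_g)\leq\sup|\varphi_g|\leq C\log\|g\|$, where $\|g\|$ is the Hilbert–Schmidt norm.

By Paul's theorem [P], there are nonzero vectors $\mathbf v,\mathbf w$ in rational representations of $SL(N+1)$, and a constant $c>0$, such that
$$c\,\mathcal M(\varphi_g)=\log\frac{\|g\mathbf w\|}{\|g\mathbf v\|}+O(1).$$
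The function $m(R)=\min_{\|g\|\leq R}\|g\mathbf w\|/\|g\mathbf v\|$ is positive, nonincreasing and semialgebraic. If it tends to zero, then $m(R)\leq R^{-\kappa}$ for some $\kappa>0$ and all large $R$. This contradicts (3.2) when $\epsilon$ is small. ∎

**Proposition 2.** *Let $P$ be a semistable Delzant polygon.*

1. *For small $\epsilon>0$ there is a symplectic potential $u_\epsilon$ with $|S(u_\epsilon)-A|\leq C\epsilon$. If $P=-P$, it can be chosen even. In particular $(X,L)$ is K-semistable.*
2. *If $\mathcal F$ is bounded below, then $\mathcal M$ is bounded below on all Kähler metrics in $c_1(L)$.*

*Proof.* Put $B_\epsilon=(1-\epsilon)A+\epsilon S(u_0)$, which is positive for small $\epsilon$. Then
$$\mathcal L_{B_\epsilon}=(1-\epsilon)\mathcal L+\epsilon\mathcal L_{S(u_0)}$$
is uniformly stable, with constant $\epsilon\lambda$ for a fixed $\lambda>0$. Let $u_\epsilon$ be the normalized solution of $S(u_\epsilon)=B_\epsilon$. If $P=-P$, take $p_0=0$; then $u_\epsilon$ is even by uniqueness. Together with Proposition 1, this proves statement 1.

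By (2.2),
$$2|P|=\mathcal L_{B_\epsilon}(u_\epsilon)\geq\epsilon\lambda\int_{\partial P}u_\epsilon\,d\sigma,$$
so $\|u_\epsilon\|_{L^1(P)}\leq C/\epsilon$. Let $\varphi_\epsilon,\varphi_0$ be the Kähler potentials of $u_\epsilon,u_0$. The segment from $u_0$ to $u_\epsilon$ has length proportional to $\|u_\epsilon-u_0\|_{L^1(P)}$, so $d_1(\varphi_\epsilon,\varphi_0)\leq C/\epsilon$. For any Kähler potential $\varphi$, (3.1) now gives
$$\mathcal M(\varphi)\geq\mathcal M(\varphi_\epsilon)-C-C\epsilon\,d_1(\varphi_0,\varphi).$$
Letting $\epsilon\to0$ proves statement 2. ∎

## §4. Null chords and the K-energy

Throughout this section $P$ is a semistable Delzant polygon. For an affine function $a$, write $a_+=\max(a,0)$ and $\Lambda(a)=\mathcal L(a_+)\geq0$. If the line $\{a=0\}$ meets the interior of $P$, its intersection with $P$ is a *chord*. The chord is *null* if $\Lambda(a)=0$.

**Theorem 1.** *Let $(X,L)$ be a K-semistable polarized toric surface with polygon $P$. The following are equivalent:*

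a) *The K-energy is not bounded below.*

b) *There are infinitely many null chords.*

c) *$P$ has two parallel edges at lattice distance $2/A$, and a null chord joins interior points of these edges.*

*When they hold, $\mathcal M\sim-c\log t$ along a smooth geodesic ray, for some $c>0$.*

We need a lemma, which goes back to [D2].

**Lemma 1.** *Let $B\geq0$. If $\mathcal L_B$ vanishes on affine functions and $\mathcal L_B(a_+)\geq0$ for all affine $a$, then $\mathcal L_B(f)\geq0$ for all continuous convex $f$.*

*Proof.* Let $Z\subset\partial P$ be a finite set containing the vertices. Let $g$ be the largest convex function on $P$ with $g\leq f$ on $Z$. Then $g\geq f$, and on $\partial P$ the function $g$ is the piecewise linear interpolation of $f|_Z$.

The domains of linearity of $g$ have their vertices in $Z$, so they are separated by chords which do not cross. Hence $g$ is an affine function plus a sum of functions $a_+$, and $\mathcal L_B(g)\geq0$. It follows that
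$$\mathcal L_B(f)\geq-\int_{\partial P}(g-f)\,d\sigma .$$
The right side tends to zero as $Z$ is refined. ∎

*Proof of Theorem 1.* The function $\Lambda$ is continuous and semialgebraic in the coefficients of $a$. Where $\{a=0\}$ defines a chord it is $C^1$. Its derivative in the direction of an affine function $b$ is $\mathcal L(b\,\mathbf 1_{\{a>0\}})$. A null chord is a minimum of $\Lambda$, so the piece $Q=P\cap\{a>0\}$ satisfies
$$\int_{Q\cap\partial P}b\,d\sigma=A\int_Qb\qquad\text{for all affine }b.\tag{4.1}$$

Suppose also that the chord joins interior points of two parallel edges at lattice distance $\delta$. Scale $a$ so that it changes by one per unit of lattice length along these edges. Then for small $s$
$$\Lambda(a+s)=\tfrac12(2-A\delta)s^2.\tag{4.2}$$

*c) implies a).* By (4.2), $\Lambda(a+s)=0$ for $|s|<s_0$. Let $\chi\geq0$ be a nonzero smooth function supported in $(-s_0,s_0)$, and set
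$$\phi=\int(a+s)_+\,\chi(s)\,ds .$$
This function is smooth and convex, with $\mathcal L(\phi)=0$ and $\phi_{ij}=\chi(-a)\,a_ia_j$. The functions $u_0+t\phi$, $t\geq0$, form a smooth geodesic ray, and by (2.3)
$$\mathcal F(u_0+t\phi)-\mathcal F(u_0)=-\int_P\log\Big(1+t\,\chi(-a)\sum u_0^{ij}a_ia_j\Big).\tag{4.3}$$
As $t\to\infty$, this is asymptotic to $-\log t$ times the area of $\{\chi(-a)>0\}$.

*b) implies c).* The null chords form an infinite semialgebraic set. It therefore contains a smooth arc of chords whose endpoints $p,p'$ stay on two fixed edges $E,E'$. We may assume that each endpoint is either a fixed vertex or remains in the interior of its edge.

Let $v,v'$ be the velocities of $p,p'$ in lattice length, counted positively when $Q$ grows. We may assume $(v,v')\neq(0,0)$. Let $\delta>0$ be the lattice distance from $p'$ to the line of $E$, and let $\delta'>0$ be that from $p$ to the line of $E'$. Differentiating (4.1) along the arc gives
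$$v\,b(p)+v'\,b(p')=A\int_0^1b\big((1-\tau)p+\tau p'\big)\big[(1-\tau)\delta v+\tau\delta'v'\big]\,d\tau .$$
Choose $b$ equal to $1-\tau$, and then to $\tau$, on the chord. With $\alpha=A\delta$ and $\alpha'=A\delta'$, we obtain
$$(6-2\alpha)v=\alpha'v',\qquad(6-2\alpha')v'=\alpha v.\tag{4.4}$$
Thus both $v$ and $v'$ are nonzero, so both endpoints are interior to their edges. The determinant of (4.4) vanishes, which means
$$(4-\alpha)(4-\alpha')=4.\tag{4.5}$$

Suppose that $E$ and $E'$ are not parallel. Then $(\dot\alpha,\dot\alpha')$ is a nonzero multiple of $(v',v)$. Differentiating (4.5) gives
$$(4-\alpha')v'+(4-\alpha)v=0 .$$
Combined with (4.5) and the first equation of (4.4), this yields $\alpha'=2\alpha-6$. By symmetry $\alpha=2\alpha'-6$. So $\alpha=\alpha'=6$ along the arc, which contradicts $\dot\alpha\neq0$.

Hence the edges are parallel and $\alpha=\alpha'$. By (4.5), $\alpha$ is $2$ or $6$. The value $6$ is excluded by (4.2), since $\Lambda\geq0$. This proves c).

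*a) implies b).* Suppose that there are only finitely many null chords, defined by affine functions $n_1,\dots,n_m$. Set
$$\rho_1=\prod_r\ell_r\prod_jn_j^2 .$$
Consider the compact semialgebraic set of affine functions $a$ such that $|\nabla a|=1$ and $\{a=0\}$ meets $P$. On this set, the function
$$r(a)=\max_{P\cap\{a=0\}}\rho_1$$
is semialgebraic. It is also continuous: chords vary continuously, and $r(a)\to0$ as $\{a=0\}$ approaches a supporting line of $P$.

The function $r$ vanishes wherever $\Lambda$ does. By the Łojasiewicz inequality [BCR], $r^N\leq C\Lambda$ for some $N\geq2$. Let $\rho=\rho_1^N$, which vanishes to second order on $\partial P$. Green's formula gives
$$\int_Pa_+\,\Delta\rho=\int_{P\cap\{a=0\}}\rho\,ds\leq C'\Lambda(a).$$
For small $c>0$, the function $B=A+c\,\Delta\rho$ therefore satisfies the hypotheses of Lemma 1. For every symplectic potential $u$ we conclude that
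$$\mathcal L(u)\geq c\int_Pu\,\Delta\rho=c\int_P\rho\,\Delta u .$$
Apply the inequality $t\mu-\log\mu\geq1+\log t$ to the two eigenvalues $\mu$ of $(u_{ij})$, with $t=c\rho$. This gives
$$\mathcal F(u)\geq2\int_P\big(1+\log(c\rho)\big)>-\infty .$$
By Proposition 2, $\mathcal M$ is bounded below. ∎

## §5. Semistable manifolds with unbounded K-energy

**Theorem 2.** *For every $n\geq2$ there is a smooth polarized variety $(X,L)$ of dimension $n$ with the following properties:*

1. *It is K-semistable, and $\inf\|S-\bar S\|_{C^0}=0$ in $c_1(L)$.*
2. *The K-energy is bounded below on the Bergman metrics of each very ample power $L^k$.*
3. *The K-energy tends to $-\infty$ along a smooth geodesic ray.*

*For $n=2$ one can take $X$ toric. For $n\geq3$ one can take $\mathrm{Aut}(X,L)$ finite.*

The polygon will consist of a rectangle and two caps. We first give a condition on the caps which implies semistability, and then construct Delzant caps satisfying it.

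Let $w$ be a positive concave piecewise linear function on $[0,h]$, with rational slopes and $w(0)=1$. Define the *cap*
$$K=\{(x,y):0\leq y\leq h,\ |x|\leq w(y)\}.$$
On each side of $K$ write $d\sigma=\beta(y)\,dy$. Thus $\beta=1/q$ along an edge with primitive vector $(\pm p,q)$. Let $\mathcal L_K(f)$ be the integral of $f\,d\sigma$ over the sides and the top of $K$, minus $\int_Kf$. Set
$$\Phi(y)=\int_0^y(y-s)\big(\beta(s)-w(s)\big)\,ds,$$
and let $V$ be the affine function with $V(0)=1$ and $V(h)=w(h)$.

**Lemma 2.** *Suppose that*
$$\Phi(h)=0,\qquad\Phi'(h)+w(h)=0,\tag{5.1}$$
$$\Phi\geq0,\qquad\beta\geq w-V\quad\text{on }[0,h].\tag{5.2}$$
*Then $\mathcal L_K(f)\geq0$ for all continuous convex $f$, with equality if $f$ is affine.*

*Proof.* Define
$$\bar f(y)=\frac12\int_{-1}^1f\big(\lambda V(y),y\big)\,d\lambda,\qquad f^\partial(y)=\frac{f(w(y),y)+f(-w(y),y)}2 .$$
For fixed $\lambda$, the curve $y\mapsto(\lambda V(y),y)$ is a straight segment. It lies in $K$, since $V\leq w$ by concavity. Hence $\bar f$ is convex.

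For $|x|\leq w(y)$ we have $\frac12\big(f(x,y)+f(-x,y)\big)\leq f^\partial(y)$. Therefore $\bar f\leq f^\partial$, and
$$\frac12\int_{-w}^{w}f\,dx\leq V\bar f+(w-V)f^\partial .$$
The top edge contributes $2w(h)\bar f(h)$ to $\mathcal L_K(f)$. Using $\beta\geq w-V$, we get
$$\begin{aligned}
\tfrac12\mathcal L_K(f)&\geq\int_0^h\big[(\beta-w+V)f^\partial-V\bar f\,\big]\,dy+w(h)\bar f(h)\\
&\geq\int_0^h\Phi''\bar f\,dy+w(h)\bar f(h).
\end{aligned}$$
By (5.1) and two integrations by parts, the last expression equals $\int\Phi\,\bar f''$, where $\bar f''$ is a nonnegative measure. It is therefore nonnegative. If $f$ is affine, apply this to $\pm f$. ∎

**Lemma 3.** *There is a cap with rational vertices which satisfies (5.1) and (5.2), and whose right side has, from bottom to top, the primitive edge vectors*
$$(-1,1),\ (-q-1,q),\ (-q,q-1),\ \dots,\ (-2,1),\ (-3,1),\ \dots,\ (-18,1)\tag{5.3}$$
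*for some integer $q$.*

*Proof.* Let $q\geq100$ be a large integer, and put
$$\epsilon=\frac1{40q},\qquad\tau=\frac1{200q^2},\qquad e_j=\frac j{40q^2},\qquad c_j=\frac1{j(j+1)}\quad(1\leq j\leq q-1).$$
Thus $4\tau<e_1<\dots<e_{q-1}<\epsilon$. The unknowns are
$$h\in(0.9,\,0.92),\qquad d\in(0.5,\,0.51),$$
and sixteen distinct numbers $t_i\in(0,4\tau)$. Set
$$w(y)=1-y-\frac{(y-h+d)_+}q-\sum_jc_j\,(y-h+e_j)_+-\sum_i(y-h+t_i)_+.\tag{5.4}$$
The successive values of $-w'$ are
$$1,\quad 1+\tfrac1q,\quad 1+\tfrac1{q-1},\quad\dots,\quad 2,\quad 3,\quad\dots,\quad 18,$$
which gives (5.3). Accordingly
$$\beta(y)=1-\Big(1-\frac1q\Big)\mathbf 1_{\{y>h-d\}}+\sum_jc_j\,\mathbf 1_{\{y>h-e_j\}}.$$
Computing $6\Phi(h)$ and $2(\Phi'(h)+w(h))$, we find that (5.1) is the system
$$h^3-3\Big(1-\frac1q\Big)d^2+\frac{d^3}q+\sum_jc_j(3e_j^2+e_j^3)+\sum_it_i^3=0,\tag{5.5}$$
$$(1-h)^2+1-2d+\frac{d^2}q+\sum_jc_je_j^2+\sum_i(t_i^2-2t_i)=0.\tag{5.6}$$

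*A real solution.* Take the $t_i$ to be $\tau\pm r_k$ and $3\tau\pm r_k'$, for $1\leq k\leq4$. Write $R=\sum r_k^2$ and $R'=\sum (r_k')^2$. Then
$$\sum t_i^3=224\tau^3+6\tau(R+3R'),\qquad\sum(t_i^2-2t_i)=80\tau^2-64\tau+2(R+R').\tag{5.7}$$
Set $R=R'=\tau^2/2$ for the moment. As $q\to\infty$, the system (5.5), (5.6) converges in $C^1$, as a system in $(h,d)$, to
$$h^3-3d^2=0,\qquad(1-h)^2+1-2d=0.$$
Eliminating $d$ gives $4h^3=3(1+(1-h)^2)^2$. The left side is smaller at $h=0.9$ and larger at $h=0.92$. So there is a solution with $0.9<h<0.92$ and $0.503<d<0.505$.

The Jacobian determinant of the limit system is $-6h^2-12d(1-h)\neq0$. By the implicit function theorem, (5.5) and (5.6) have a solution $(h,d)$ in the required range for all large $q$. We fix such a $q$.

*A rational solution.* Replace $h$ and $d$ by nearby rational numbers. By (5.7), equations (5.5) and (5.6) become an invertible linear system for $(R,R')$ with rational coefficients. Its solution is rational and close to $(\tau^2/2,\tau^2/2)$, so $0<R,R'<\tau^2$.

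By Lagrange's theorem, the sphere $\sum r_k^2=R$ has a rational point. Its rational points are then dense, by stereographic projection. We may therefore choose rational numbers $r_1>r_2>r_3>r_4>0$ on it, and likewise the $r_k'$. The resulting $t_i$ are rational and distinct, and lie in $(0,4\tau)$. Thus $K$ has rational vertices and satisfies (5.1).

*The inequalities.* Since $\sum c_j<1$, the two sums in (5.4) add up to at most $17\epsilon$. Hence
$$1-y-\frac1q\leq w(y)\leq1-y\qquad(0\leq y\leq h),$$
because $d/q+17\epsilon\leq1/q$. The affine function $V$ obeys the same bounds, since it obeys them at $0$ and $h$. It follows that $w-V\leq1/q\leq\beta$. We also get $w\geq w(h)\geq0.07$.

It remains to check that $\Phi\geq0$.

- On $[0,h-d]$ we have $\Phi=y^3/6$.
- On $[h-\epsilon,h]$ we have $|\Phi''|\leq1$, so $\Phi'\leq-w(h)+\epsilon<0$. Hence $\Phi\geq\Phi(h)=0$.
- On $[h-d,h-\epsilon]$ we have $\Phi''=1/q-w<0$. So $\Phi$ is concave there, and it is nonnegative at both ends.

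This proves (5.2). ∎

*Proof of Theorem 2.* Let $K$ be the cap of Lemma 3, and let $b>0$ be rational. Define
$$P=\big([-1,1]\times[-b,b]\big)\ \cup\ \big(K+(0,b)\big)\ \cup\ \big(-K-(0,b)\big).\tag{5.8}$$
This is a convex polygon, symmetric about both axes. Consider the list (5.3), preceded by $(0,1)$ and followed by $(-1,0)$. Any two consecutive vectors in it have determinant one, so $P$ is Delzant.

The functional $\mathcal L_1$ of (2.1) is the sum of the functionals of the two caps and of
$$\int_{-b}^b\Big[f(1,y)+f(-1,y)-\int_{-1}^1f(x,y)\,dx\Big]\,dy.\tag{5.9}$$
Each of these three terms vanishes on affine functions and is nonnegative on convex functions. For the caps this is Lemma 2, and for (5.9) it is convexity in $x$. Therefore $A=1$, and $P$ is semistable. Statements 1 and 2 for the toric surface $(X,L)$ follow from Propositions 2 and 1.

Now let $\phi=\phi(y)$ be smooth, even, convex and not affine, with $\phi''$ supported in $(-b,b)$. It is affine on each cap, and it annihilates (5.9). So $\mathcal L(\phi)=0$, and as in (4.3)
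$$\mathcal F(u_0+t\phi)-\mathcal F(u_0)=-\int_P\log\big(1+t\,\phi''u_0^{22}\big)\longrightarrow-\infty.\tag{5.10}$$
This proves the theorem for $n=2$.

Let $n\geq3$. The self-intersection of the toric curve corresponding to an edge vector $\mathbf e_i$ is given by $\mathbf e_{i-1}+\mathbf e_{i+1}=-(D_i^2)\,\mathbf e_i$. Any three consecutive edge vectors of $P$ lie in an open half-plane, so every $D_i^2$ is negative. Every holomorphic vector field on $X$ is thus tangent to the toric boundary, and so belongs to the Lie algebra $\mathfrak t$ of the torus. Since $P=-P$, inversion on the torus extends to an involution of $(X,L)$. It acts by $-1$ on $\mathfrak t$ and preserves the metrics with even symplectic potential.

Let $C$ be a curve of genus $3$ with a fixed point free involution, and let
$$X'=(X\times C^{n-2})/\mathbf Z_2 ,$$
where $\mathbf Z_2$ acts on all factors. The action is free, so $X'$ is smooth. It is polarized by the descent of $(L\boxtimes K_{C^{n-2}})^2$. A holomorphic vector field on $X'$ lifts to an invariant element of $\mathfrak t$, and is therefore zero. So the polarized automorphism group is finite.

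The potentials $u_\epsilon$ of Proposition 2 are even, and so are the potentials $u_0+t\phi$. Their products with the hyperbolic metrics on the factors $C$ descend to $X'$. The first family has $\|S-\bar S\|_{C^0}\to0$, which gives statements 1 and 2 by Proposition 1. The second is a smooth geodesic ray along which the K-energy changes by a positive multiple of (5.10). This gives statement 3. ∎

Finally we turn to property iv) of the Introduction. A K-polystable scheme is in particular reduced, so it is enough to consider reduced central fibers.

**Theorem 3.** *Let $(X,L)$ be the toric surface defined by (5.8), and let $Y$ be the central fiber of a torus equivariant test configuration of $(X,L)$. If $Y$ is reduced, then it has a test configuration with zero Donaldson–Futaki invariant whose central fiber has more irreducible components than $Y$. In particular, $Y$ is not K-polystable.*

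*Proof.* Since $Y$ is reduced, the total space is normal. The test configuration is therefore given by a rational piecewise linear convex function on $P$. The components of $Y$ correspond to its domains of linearity $P_i$. For large divisible $k$, the space $H^0(Y,L^k)$ has a basis of weight vectors $s_m$, one for each $m\in kP\cap\mathbf Z^2$.

Choose a rational $c\in(-b,b)$ such that the line $y=c$ meets the interior of some $P_i$, and put $g=(y-c)_+$. Filter the coordinate ring of $Y$ by giving $s_m$ the level $-k\,g(m/k)$. This filtration is multiplicative because $g$ is convex. It is finitely generated because $g$ is rational and piecewise linear. It thus defines a test configuration of $Y$.

The dimensions and total weights of this test configuration agree with those of the test configuration of $X$ defined by $g$. Its Donaldson–Futaki invariant is therefore a multiple of $\mathcal L(g)$, which is zero. The components of its central fiber correspond to the polygons obtained by cutting the $P_i$ along $y=c$. There are more of these than of the $P_i$. ∎

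*Remark 1.* Invariant metrics of almost constant scalar curvature on this surface must collapse. For $\phi$ as in (5.10), formula (2.2) gives
$$\int_P\phi''u^{22}=\int_P\big(A-S(u)\big)\phi .$$
The function $u^{22}$ is proportional to the squared length of the Killing field with Hamiltonian $y$. Hence these circles shrink, locally in $L^1$, over the rectangle $|y|<b$ whenever $\|S-\bar S\|_{L^1}\to0$. For large $b$ the rectangle carries an arbitrarily large fraction of the volume. This bears on [TZ, Question 6.3], which asks when such metrics can be chosen to converge to finitely many complete pieces of finite volume.

*Remark 2.* The toric surface is strictly K-semistable. We do not know whether the K-energy of a K-polystable manifold can be unbounded below. Also, Theorem 3 treats only equivariant degenerations. These are the ones that geometric invariant theory provides [K], but we have not excluded a K-polystable limit which breaks the torus action.
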